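\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Prim}{Prim}

\title{A Toda bracket and the rigidity of the $E(n)$-local categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $E(n)$-local stable homotopy category is rigid at the
prime $2$ for every $n\geq 1$. This extends a theorem of Roitzheim for
$n=1$ to all heights. More generally, at any prime, a stable homotopy
theory governed by $E(n)_*E(n)$-comodules is the $E(n)$-local category as
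soon as it detects the first Hopf map. The proof uses no information about
the homotopy groups of the $E(n)$-local sphere.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about a stable homotopy theory is whether it can be
recovered from its triangulated homotopy category. When it can, the theory
is called \emph{rigid}.

Schwede proved that the category of spectra is rigid, first at the prime
$2$ \cite{Sc1} and then integrally \cite{Sc2}. For the categories $\Sp_n$
of $E(n)$-local spectra, the answer depends on the prime. When $p$ is large
compared with $n$, they have exotic algebraic models, as proposed by Franke
\cite{Fr} and established by Patchkoria and Pstr\k{a}gowski \cite{PP}. On
the other hand, Roitzheim showed that $\Sp_1$ is rigid at the prime $2$
\cite{Ro}, and Ishak did the same for $K(1)$-local spectra \cite{Is}. To
our knowledge, $\Sp_n$ was not known to be rigid for any $n\geq 2$ at any
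prime.

Roitzheim's proof follows generators of $\pi_*L_1S^0$ through an exact
equivalence, using their products and Toda brackets. This requires detailed
knowledge of the homotopy groups, which is not available at a general
height.

Our argument instead resembles the one by which Isaksen and Xu found the Adams
differential $d_2(D_1)$ \cite{IX}. They placed the unknown in the bracket
$\langle h_1,h_0,-\rangle$. The resulting constraint is empty classically,
so they evaluated it in an auxiliary theory, the motivic one, where it
leaves only one possibility. They then carried the answer back.

In this note the unknown is a whole homotopy theory, and the bracket is the
same one, $\langle\eta,2,-\rangle$. It acts on complex oriented theories as
multiplication by $v_1$, so it vanishes on the Morava $K$-theories of height
at least $2$. Our auxiliary theory is $K$-theory. There the bracket is
invertible, and by a theorem of Adams and Priddy \cite{AP} this leaves only
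one possibility. An integrality argument going back to Hattori \cite{Ha} and
Stong \cite{St} carries the answer back to height $n$. Unlike
\cite{IX}, we do not need motivic spectra.

Our main result, Theorem \ref{thm:main}, holds at all primes and does not
assume a triangulated equivalence. It has the following consequences for
rigidity. We write $L$ for $E(n)$-localization and $h\C$ for the homotopy
category of $\C$.

\begin{thm}
\label{thm:two}
Let $p=2$ and $n\geq 1$. Let $\C$ be a presentable stable
$\infty$-category, and let $\Phi\colon h\Sp_n\to h\C$ be an equivalence of
triangulated categories. Then the functor $Z\mapsto \Phi(LS^0)\wedge Z$ is
an equivalence of $\infty$-categories $\Sp_n\to\C$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:model}, the equivalence $\Phi$ makes $\C$ into a model in
the sense of Definition \ref{defn:model}. This model detects $\eta$ by Lemma
\ref{lem:eta}. Now apply Theorem \ref{thm:main}.
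\end{proof}

\begin{thm}
\label{thm:odd}
Let $p$ be odd and $n\geq 1$. Let $\C$ be a presentable stable
$\infty$-category, let $\Phi\colon h\Sp_n\to h\C$ be an equivalence of
triangulated categories, and put $X=\Phi(LS^0)$. If the element
$\Phi^{-1}(X\wedge\alpha_1)$ of $\pi_{2p-3}LS^0$ has nonzero $e$-invariant,
then $X\wedge-$ is an equivalence $\Sp_n\to\C$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:model}, we have a model that detects $\alpha_1$. Again
Theorem \ref{thm:main} applies.
\end{proof}

\begin{rem}
The hypothesis on $\alpha_1$ cannot be dropped, because of the algebraic
models at large primes. We do not determine the odd primes and heights for
which it holds automatically. We also do not treat the $K(n)$-local
categories.
\end{rem}

\section{The equivalence}

Fix a prime $p$ and a height $n\geq1$. All spectra are $p$-local. Put
$q=2p-2$, $E=E(n)$ and $K=E(1)$. Let $\alpha\in\pi_{q-1}S^0$ be $\eta$ if
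$p=2$ and $\alpha_1$ if $p$ is odd. An \emph{even complex} is a finite
spectrum whose cells all have even dimension. For a $\Z_{(p)}$-module $M$,
we write $\widehat M=M\otimes\Z_p$. This is a tensor product rather than a
completion, so it is exact and faithful and it commutes with colimits.

We will use four results from the literature.

\begin{enumerate}
\item[(A)] There is an exact, sum-preserving functor $M\mapsto M_K$ from
graded $E_*E$-comodules to graded $K_*K$-comodules, with
$(E_*Z)_K=K_*Z$. The ring $B=K_*E$ is flat over $E_*$, and there is a
natural isomorphism $B\otimes_{E_*}M\cong B\otimes_{K_*}M_K$
\cite{HS2,Na}. On the stack of formal groups, this functor is restriction
from heights at most $n$ to heights at most $1$.

\item[(B)] An evenly graded Landweber exact spectrum $F$ is the minimal weak
colimit of a filtered diagram of even complexes $Z_i$
\cite[Section 2]{HS1}. That is, every homology theory takes $F$ to the
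colimit of its values on the $Z_i$, and every compatible family of homotopy
classes $Z_i\to Y$ extends to $F$.

\item[(C)] The functor $L$ is smashing, and the $E$-based Adams spectral
sequence converges for every $E$-local spectrum \cite{Ra,HSa}.

\item[(D)] Let $Y$ be a bounded below $p$-complete spectrum whose homotopy
groups are finitely generated over $\Z_p$. If $H^*(Y;\mathbb F_p)$ is
isomorphic to $A/A(Q_0,Q_1)$ as a module over the Steenrod algebra $A$, then
$Y\simeq BP\langle1\rangle^\wedge_p$. This goes back to \cite{AP}; see
\cite{AL} for the statement in this form.
\end{enumerate}

For an $E_*E$-comodule $M$, let $V(M)=\Prim(M\otimes\Q)$ be the graded
vector space of rational primitives. Since
$E_*E\otimes\Q=E_*\otimes E_*\otimes\Q$, the functor $V$ is exact, and
\[
M\otimes\Q=E_*\otimes V(M),\qquad M_K\otimes\Q=K_*\otimes V(M).
\]
By naturality, the isomorphism in (A) is rationally the identity of
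$B\otimes V(M)$. If $M$ is torsion-free then so is $M_K$, and we regard both
as lattices in their rationalizations.

The passage from height $1$ to height $n$ rests on the following form of
the Hattori--Stong theorem.

\begin{lem}
\label{lem:HS}
Let $M$ and $N$ be $E_*E$-comodules that are free of finite rank over $E_*$.
Let $\theta\colon \widehat{V(M)}\to\widehat{V(N)}$ be an isomorphism of
graded $\Q_p$-vector spaces such that $1\otimes\theta$ carries
$\widehat{M_K}$ onto $\widehat{N_K}$. Then $1\otimes\theta$ restricts to an
isomorphism of comodules $\widehat M\to\widehat N$.
\end{lem}

\begin{proof}
The ring $B/p$ is nonzero because $K(1)_*E\neq0$, and it is flat over the
domain $E_*/p$. Therefore $E_*/p\to B/p$ is injective. As $E_*$ and $B$ are
torsion-free, the map $E_*\otimes\Q/\Z\to B\otimes\Q/\Z$ is also injective.
Tensor this map with the flat $E_*$-module $\widehat M$. We find that an
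element of $\widehat M\otimes\Q$ lies in $\widehat M$ exactly when its image
in $B\otimes_{E_*}\widehat M\otimes\Q$ lies in $B\otimes_{E_*}\widehat M$.
By (A), this last module is the $B$-span of $\widehat{M_K}$. Thus
\[
\widehat M=\bigl(E_*\otimes \widehat{V(M)}\bigr)\cap
\bigl(B\cdot\widehat{M_K}\bigr)
\]
inside $B\otimes\widehat{V(M)}$, and likewise for $N$. So $1\otimes\theta$
carries $\widehat M$ onto $\widehat N$. It is a comodule map because it is
$E_*$-linear and takes primitive generators to primitives.
\end{proof}

\begin{rem}
Geometrically, the formal groups of height at least $2$ form a locus of
codimension $2$, and a vector bundle is determined by its restriction to
the complement.
\end{rem}

Next we say what it means for a homotopy theory to be governed by
$E_*E$-comodules.

\begin{defn}
\label{defn:model}
A \emph{model} consists of a $p$-local presentable stable $\infty$-category
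$\C$, a compact generator $X$, and a functor $\cH$ from $h\C$ to graded
$E_*E$-comodules, with the following properties.
\begin{enumerate}
\item The functor $\cH$ is a homology theory: it takes cofiber sequences to
exact sequences, sums to sums, and suspension to the shift. Moreover,
$\cH X=E_*$.
\item If $\Ext^s_{E_*E}(E_*,\cH Y)=0$ for all $s>0$, then $\cH$ induces an
isomorphism $[X,Y]_*\to\Prim\cH Y$.
\end{enumerate}
For a spectrum $Z$, put $T(Z)=\cH(X\wedge Z)$. The model \emph{detects
$\alpha$} if the extension of comodules
\[
0\to E_*\to T(C\alpha)\to\Sigma^qE_*\to0
\]
does not split.
\end{defn}

Property (2) holds whenever $\C$ has a convergent Adams--Novikov spectral
sequence based on $\cH$. It implies that $Y=0$ whenever $\cH Y=0$.

Fix a model. The functor $T$ is a homology theory on spectra, and $T(Z)$ is
free of finite rank over $E_*$ when $Z$ is an even complex. The functor
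$V(T(-))$ is a homology theory with coefficients $\Q$ in degree zero, so
\[
V(T(Z))=H_*(Z;\Q)=V(E_*Z).
\]
For an even complex $Z$, we may therefore compare $T(Z)$ and $E_*Z$ as two
lattices in $E_*\otimes H_*(Z;\Q)$.

By (A), the functor $T(-)_K$ is also a homology theory. Let $\bK$ be a
spectrum that represents it \cite{Ad}. Then
$\pi_*\bK=K_*=\Z_{(p)}[v_1^{\pm1}]$. We do not know in advance that $\bK$ is
a ring spectrum or a $K$-module.

\begin{lem}
\label{lem:bracket}
Suppose that the model detects $\alpha$. Then for every multiple $m$ of $q$,
the $k$-invariant that connects $\pi_m\bK$ to $\pi_{m+q}\bK$ is nonzero.
\end{lem}

\begin{proof}
The complex $C\alpha$ has cells in dimensions $0$ and $q$. So the maps
\[
\bK\longleftarrow\tau_{\geq m}\bK\longrightarrow\tau_{[m,m+q]}\bK
\]
induce isomorphisms on $\pi_{m+q}(-\wedge C\alpha)$. If the $k$-invariant
were zero, then $\tau_{[m,m+q]}\bK$ would be a wedge of two
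Eilenberg--Mac Lane spectra. We would then have
\[
\bK_{m+q}(C\alpha)=\bigl(K_{m+q}\otimes H_0(C\alpha)\bigr)\oplus
\bigl(K_m\otimes H_q(C\alpha)\bigr)
\]
inside $K_*\otimes H_*(C\alpha;\Q)$, with $\Z_{(p)}$-homology on the right.

The lattice $T(C\alpha)_K$ is a $K_*$-module concentrated in degrees
divisible by $q$, so it would equal $K_*\otimes H_*(C\alpha)$. Apply Lemma
\ref{lem:HS} with $\theta$ the identity and with $N=E_*\otimes H_*(C\alpha)$
the split comodule. It gives $\widehat{T(C\alpha)}=\widehat N$, and hence
$T(C\alpha)=N$. This contradicts the assumption that the model detects
$\alpha$.
\end{proof}

\begin{rem}
These $k$-invariants record the Toda bracket $\langle\alpha,p,-\rangle$ on
the homotopy groups of $\bK/p$. The lemma says that this bracket is an
isomorphism from each nonzero homotopy group to the next. For $n\geq2$, the
same bracket is zero on $K(n)_*$, which is why we leave height $n$ in order
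to use it.
\end{rem}

\begin{cor}
\label{cor:K}
If the model detects $\alpha$, then $\bK^\wedge_p\simeq K^\wedge_p$.
\end{cor}

\begin{proof}
Let $m$ be a multiple of $q$, and put $Y_m=\tau_{\geq m}\bK$. We compute the
mod $p$ cohomology of $Y_m$ from its Postnikov tower, as in \cite{AP}. Each
layer contributes a shift of $A/AQ_0$.

The group $H^{q+1}(H\Z_{(p)};\Z_{(p)})$ has order $p$, and the mod $p$
reduction of a generator is a unit multiple of $Q_1$ modulo $AQ_0$. By Lemma
\ref{lem:bracket}, the first differential of the Postnikov spectral sequence
therefore gives the complex
\[
\cdots\xrightarrow{\ \cdot Q_1\ }A/AQ_0\xrightarrow{\ \cdot Q_1\ }A/AQ_0
\xrightarrow{\ \cdot Q_1\ }A/AQ_0,
\]
up to units and shifts. Since $A$ is free over the exterior algebra on $Q_0$
and $Q_1$, this complex is exact except at the right end. Thus
$H^*Y_m\cong\Sigma^mA/A(Q_0,Q_1)$, and (D) gives
$(Y_m)^\wedge_p\simeq\Sigma^mBP\langle1\rangle^\wedge_p$.

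It follows that $L_{K(1)}Y_m\simeq K^\wedge_p$, and that
$(Y_m)^\wedge_p\to L_{K(1)}Y_m$ is an isomorphism on $\pi_i$ for $i\geq m$.
The cofiber of $Y_m\to\bK$ is bounded above, so it is $K(1)$-acyclic. Hence
$L_{K(1)}\bK\simeq K^\wedge_p$, and $\bK^\wedge_p\to L_{K(1)}\bK$ is an
isomorphism on $\pi_i$ for $i\geq m$. As $m$ is arbitrary, this map is an
equivalence.
\end{proof}

We can now return to height $n$.

\begin{cor}
\label{cor:E}
If the model detects $\alpha$, then there is an isomorphism of comodules
$\widehat{E_*Z}\cong\widehat{T(Z)}$, natural in the even complex $Z$.
\end{cor}

\begin{proof}
Corollary \ref{cor:K} gives an isomorphism
$\rho\colon\widehat{K_*Z}\to\widehat{T(Z)_K}$ of homology theories on finite
spectra. It is $\Z_p$-linear, but it need not be $K_*$-linear. For $Z=S^0$,
it acts in each degree $i$ divisible by $q$ as multiplication by some unit
$c_i\in\Z_p^\times$. A map of rational homology theories is determined by
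its effect on coefficients. So, for every finite $Z$, the rationalization of
$\rho$ is multiplication by $c_i$ on $K_i\otimes H_*(Z;\Q_p)$.

Let $Z$ be an even complex. Define an automorphism $\theta$ of
$H_*(Z;\Q_p)$ to be multiplication by $c_{r-2k}$ on $H_{2k}$, where $r$ is
determined by $0\leq r<q$ and $r\equiv 2k\pmod q$. Then $1\otimes\theta$
agrees with $\rho$ in total degrees $0,\dots,q-1$. The map $1\otimes\theta$
is $K_*$-linear, and both $\widehat{K_*Z}$ and $\widehat{T(Z)_K}$ are
$K_*$-submodules. Therefore $1\otimes\theta$ carries the first lattice onto
the second in every degree.

Lemma \ref{lem:HS} now gives the required isomorphism. It is natural in $Z$
because $\theta$ is.
\end{proof}

\begin{thm}
\label{thm:main}
If a model $(\C,X,\cH)$ detects $\alpha$, then $X\wedge-$ is an equivalence
of $\infty$-categories $\Sp_n\to\C$.
\end{thm}

\begin{proof}
Let $R$ be the endomorphism ring spectrum of $X$. Since $X$ is compact,
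$[X,X\wedge Z]_*=\pi_*(R\wedge Z)$ for every spectrum $Z$. We will show that
the unit $S^0\to R$ is an $E$-localization.

First we show that the unit is an $E$-equivalence. Write $E$ as a minimal
weak colimit of even complexes, using (B). Corollary \ref{cor:E} then gives
an isomorphism of comodules
\[
\widehat{T(E)}\cong\widehat{E_*E}.
\]
The right side is an extended comodule, and the cobar complex commutes with
tensoring with $\Z_p$. So $\Ext^s_{E_*E}(E_*,T(E))=0$ for $s>0$. By property
(2) of a model, $\pi_*(R\wedge E)=\Prim T(E)$. Consider the composite
\[
\widehat{E_{2k}}\longrightarrow\widehat{\pi_{2k}(R\wedge E)}\cong
\Prim_{2k}\widehat{E_*E}=\widehat{E_{2k}}.
\]
By naturality for the maps $S^{2k}\to E$, it is multiplication by the unit
of $\Z_p$ through which the isomorphism of Corollary \ref{cor:E} acts for
$Z=S^{2k}$. Both $E$ and $R\wedge E$ have no homotopy in odd degrees. Thus
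$E\to R\wedge E$ is an equivalence.

Next we show that $R$ is $E$-local. Let $\bE$ be a spectrum that represents
the homology theory $\widehat{T(-)}$, and let $\widehat E$ be the Landweber
exact spectrum with coefficients $\widehat{E_*}$. The dual of an even
complex is an even complex. So Corollary \ref{cor:E} gives isomorphisms
$[Z,\widehat E]\cong[Z,\bE]$, natural in the even complex $Z$. Apply these
to the maps $Z_i\to\widehat E$ provided by (B). The resulting compatible
family extends to a map $\widehat E\to\bE$, which induces the given
isomorphisms when $Z$ is an even sphere. Neither spectrum has homotopy in
odd degrees, so this map is an equivalence.

Now let $C$ be the fiber of $S^0\to LS^0$. Since $E\wedge C=0$, we have
$\bE\wedge C=0$, and hence $\cH(X\wedge C)=0$. It follows that
$X\wedge C=0$. Thus $X\simeq X\wedge LS^0$ and $R\simeq R\wedge LS^0$. In
particular, $R$ is $E$-local by (C).

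We have shown that $LS^0\to R$ is an equivalence. So the colimit-preserving
functor $X\wedge-\colon\Sp_n\to\C$ takes the compact generator $LS^0$ to the
compact generator $X$, and it induces an isomorphism on their graded
endomorphism rings. Such a functor is an equivalence.
\end{proof}

\begin{rem}
The equivalence $\widehat E\simeq\bE$ shows that $E_*$ and $T$ vanish on the
same maps. So the equivalence of Theorem \ref{thm:main} also preserves
Adams--Novikov filtrations. In this sense, once the first Hopf map is
detected, every Adams--Novikov differential and every hidden extension for
$LS^0$ is forced.
\end{rem}

It remains to explain how a triangulated equivalence gives a model. For
$x\in\pi_{q-1}LS^0$, the $K$-homology of the cone on $x$ is an extension of
comodules. Its class in $\Ext^{1,q}_{K_*K}(K_*,K_*)$ is the $e$-invariant
$e(x)$. This group has order $p$ and is generated by $e(\alpha)$.

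\begin{lem}
\label{lem:model}
Let $\C$ be a presentable stable $\infty$-category, and let
$\Phi\colon h\Sp_n\to h\C$ be an equivalence of triangulated categories.
Then $X=\Phi(LS^0)$ and $\cH=E_*\circ\Phi^{-1}$ make $\C$ into a model. This
model detects $\alpha$ if the element $\alpha'=\Phi^{-1}(X\wedge\alpha)$ of
$\pi_{q-1}LS^0$ has nonzero $e$-invariant.
\end{lem}

\begin{proof}
Being $p$-local and having a given compact generator are properties of the
triangulated homotopy category. The object $LS^0$ is a compact generator of
$\Sp_n$ because $L$ is smashing. Property (1) is clear, and property (2)
follows from the convergence statement in (C).

The comodule $T(C\alpha)$ is the $E$-homology of the cone on $\alpha'$. If
this extension splits, then so does its image under $M\mapsto M_K$, and so
$e(\alpha')=0$.
\end{proof}

At the prime $2$, the triangulated structure supplies the hypothesis. The
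idea of using the mod $2$ Moore spectrum for this purpose is due to Schwede
\cite{Sc1}, and it is also used in \cite{Ro}.

\begin{lem}
\label{lem:eta}
If $p=2$, then the model of Lemma \ref{lem:model} detects $\eta$.
\end{lem}

\begin{proof}
Consider the cofiber sequence
\[
S^0\xrightarrow{\ 2\ }S^0\xrightarrow{\ i\ }S^0/2\xrightarrow{\ j\ }S^1.
\]
Twice the identity of $S^0/2$ is the composite $i\eta j$. The exact functor
$\Phi^{-1}(X\wedge-)$ takes this sequence to a distinguished triangle on the
map $2\colon LS^0\to LS^0$. That triangle is isomorphic to the localization
of the displayed one, by an isomorphism that is the identity on the spheres.
Writing $\eta'=\Phi^{-1}(X\wedge\eta)$, we conclude that
\[
i\eta' j=2=i\eta j
\]
in $[S^0/2,LS^0/2]$.

Put $\delta=\eta'-\eta$. Since $i\delta j=0$, we have $\delta j=2g$ for some
$g\colon S^0/2\to LS^0$. Let $y=gi$ in $\pi_0LS^0$. Then $2y=0$, and
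$2g=gi\eta j=y\eta j$. Thus $(\delta-y\eta)j=0$, so
\[
\eta'=\eta+y\eta+2z
\]
for some $z\in\pi_1LS^0$. The torsion element $y$ induces zero on $K_*$, so
$e(y\eta)=0$. Also $e(2z)=0$, because the $e$-invariant takes values in a
group of order $2$. Therefore $e(\eta')=e(\eta)\neq0$.
\end{proof}

\begin{rem}
Lemma \ref{lem:eta} is the only step that needs $p=2$. At an odd prime,
$p$ times the identity of $S^0/p$ is zero, so the same argument says nothing
about $\alpha_1$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Ad}
J. F. Adams.
A variant of E. H. Brown's representability theorem.
Topology 10 (1971), 185--198.

\bibitem{AP}
J. F. Adams and S. B. Priddy.
Uniqueness of $BSO$.
Math. Proc. Cambridge Philos. Soc. 80 (1976), 475--509.

\bibitem{AL}
V. Angeltveit and J. A. Lind.
Uniqueness of $BP\langle n\rangle$.
J. Homotopy Relat. Struct. 12 (2017), 17--30.

\bibitem{Fr}
J. Franke.
Uniqueness theorems for certain triangulated categories possessing an Adams
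spectral sequence.
Preprint (1996).

\bibitem{Ha}
A. Hattori.
Integral characteristic numbers for weakly almost complex manifolds.
Topology 5 (1966), 259--280.

\bibitem{HSa}
M. Hovey and H. Sadofsky.
Invertible spectra in the $E(n)$-local stable homotopy category.
J. London Math. Soc. 60 (1999), 284--302.

\bibitem{HS1}
M. Hovey and N. P. Strickland.
Morava $K$-theories and localisation.
Mem. Amer. Math. Soc. 139 (1999), no. 666.

\bibitem{HS2}
M. Hovey and N. P. Strickland.
Comodules and Landweber exact homology theories.
Adv. Math. 192 (2005), 427--456.

\bibitem{IX}
D. C. Isaksen and Z. Xu.
Motivic stable homotopy and the stable 51 and 52 stems.
Topology Appl. 190 (2015), 31--34.

\bibitem{Is}
J. Ishak.
Rigidity of the $K(1)$-local stable homotopy category.
Homology Homotopy Appl. 21 (2019), 261--278.

\bibitem{Na}
N. Naumann.
The stack of formal groups in stable homotopy theory.
Adv. Math. 215 (2007), 569--600.

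\bibitem{PP}
I. Patchkoria and P. Pstr\k{a}gowski.
Adams spectral sequences and Franke's algebraicity conjecture.
arXiv:2110.03669.

\bibitem{Ra}
D. C. Ravenel.
Nilpotence and periodicity in stable homotopy theory.
Ann. of Math. Studies 128, Princeton University Press, 1992.

\bibitem{Ro}
C. Roitzheim.
Rigidity and exotic models for the $K$-local stable homotopy category.
Geom. Topol. 11 (2007), 1855--1886.

\bibitem{Sc1}
S. Schwede.
The stable homotopy category has a unique model at the prime $2$.
Adv. Math. 164 (2001), 24--40.

\bibitem{Sc2}
S. Schwede.
The stable homotopy category is rigid.
Ann. of Math. 166 (2007), 837--863.

\bibitem{St}
R. E. Stong.
Relations among characteristic numbers. I.
Topology 4 (1965), 267--281.

\end{thebibliography}
\end{document}
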